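\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[hmargin=1.25in, vmargin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\SI}{\mathcal{SI}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\p}[1]{\medskip\noindent {\bf #1.}}

\title{Finite generation of the hyperelliptic Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A mapping class lies in the hyperelliptic Torelli group if it commutes with a chosen hyperelliptic involution and induces the identity on homology. In genus two this group is not finitely generated. We prove that in every genus $g\geq 3$ it is generated by finitely many Dehn twists about symmetric separating curves. As applications, we determine the $n$ for which the kernel of the Burau representation of $B_n$ at $t=-1$ is finitely generated, and we give an algorithm that factors an arbitrary element into twists from a fixed finite list.
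\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be a closed oriented surface of genus $g$ with a hyperelliptic involution $s$, and let $S_g^1$ be the complement of an invariant open disk. The hyperelliptic Torelli groups $\SI(S_g)$ and $\SI(S_g^1)$ consist of the mapping classes that have $s$-equivariant representatives and induce the identity on first homology. A curve is \emph{symmetric} if $s$ preserves it.

Brendle, Margalit, and Putman \cite{BMP} proved Hain's conjecture that these groups are generated by the Dehn twists about symmetric separating curves; curves of genus 1 and 2 suffice. Brendle and Margalit \cite{factor} gave an algorithm that finds such factorizations for elements fixing a symmetric nonseparating curve. Both results draw on an infinite supply of twists. In genus two this is unavoidable, since $\SI(S_2)$ is the full Torelli group, which is not finitely generated \cite{MM,Mess}. For $g\geq 3$, the question of whether $\SI(S_g)$, or even its abelianization, is finitely generated is raised in \cite[Section 1]{BMP} and \cite[Question 11.6]{MW}. To our knowledge it has remained open for every such $g$. We answer it in all cases.

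\begin{thm}\label{thm:main}
For every $g\geq 3$, the groups $\SI(S_g)$ and $\SI(S_g^1)$ are finitely generated. Each is generated by finitely many Dehn twists about symmetric separating curves of genus 1 and 2.
\end{thm}

The range of $g$ is sharp. Moreover, $\SI(S_3)$ is not finitely presentable, because its second homology has infinite rank \cite{BCM}; see also \cite{Spiridonov}.

\p{The Burau representation} Write $\BI_n$ for the kernel of the unreduced Burau representation of the braid group $B_n$ at $t=-1$. Then $\BI_{2g+1}\cong\SI(S_g^1)$; see \cite{BMP}.

\begin{cor}\label{cor:burau}
The group $\BI_n$ is finitely generated if and only if $n\notin\{4,5,6\}$.
\end{cor}

\p{Algorithmic factorizations} Theorem~\ref{thm:main} lets us factor all elements, not only those that fix a curve, and to do so with one finite list of twists.

\begin{thm}\label{thm:alg}
Let $g\geq 3$. One can compute a finite set $\T$ of Dehn twists about symmetric separating curves of genus 1 and 2 in $S_g^1$ with the following property. There are a constant $C$ and an algorithm that rewrites any word of length $\ell$ in the standard generators of $B_{2g+1}$, representing an element of $\SI(S_g^1)$, as a product of at most $C^\ell$ elements of $\T^{\pm1}$. No subexponential bound holds for any finite generating set.
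\end{thm}

Our proof of Theorem~\ref{thm:main} includes a compactness argument, and $\T$ is found by a terminating search. We do not obtain a closed-form list of generators or an estimate of their number.

\p{The strategy} We first show that the stabilizer of a symmetric nonseparating curve lies in a finitely generated subgroup (Section~\ref{sec:stab}). For the kernel of its Birman exact sequence, which is the group studied in \cite{factor}, we use the Bieri--Neumann--Strebel invariant \cite{BNS}. Combining this invariant with Zariski density is an idea of Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP}, and our ultrametric spaces are a form of Brown's criterion in terms of trees \cite{Brown}.

Next we prove that a graph of homologous curves is connected (Section~\ref{sec:conn}). The model is the argument of Hatcher--Margalit \cite{HM} with the complex of cycles \cite{BBM}, whose symmetric version appears in \cite{BCM}. The lack of a connectivity theorem of this kind is noted in \cite{BMP}, and ours also gives a new proof of Hain's conjecture.

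Finally we combine these results with bounded generation of the symplectic group (Section~\ref{sec:fg}). The idea of using bounded generation in this setting comes from Gaifullin's work on the homology of Torelli groups \cite{Gaifullin}.

\section{Stabilizers of arcs}\label{sec:stab}

In this section we show that each arc stabilizer lies in a finitely generated subgroup. From here on $g\geq 3$, and $[x,y]=xyx^{-1}y^{-1}$.

\p{The setup} The quotient $\Sigma=S_g/\langle s\rangle$ is a sphere with a set $P$ of $2g+2$ marked points. Let $G=\Mod(\Sigma,P)$. Lifting to $S_g$ gives a homomorphism $\rho:G\to\PSp_{2g}(\Z)$, and by the Birman--Hilden theorem $N=\ker\rho$ is isomorphic to $\SI(S_g)$; see \cite[Section 9.4]{primer}. The group $N$ consists of pure mapping classes. By a theorem of A'Campo \cite{ACampo}, the pure braid group on $2h+1$ strands maps onto the level 2 subgroup of $\Sp_{2h}(\Z)$. In particular, the pure subgroup of $G$ maps onto the level 2 subgroup of $\PSp_{2g}(\Z)$.

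An essential simple closed curve $c$ in $\Sigma-P$ is \emph{even} or \emph{odd} according to the number of marked points on either side. If $c$ is odd, then a lift of $T_c$ acts by $-I$ on the homology of one side and by $I$ on that of the other, and $T_c^2\in N$. If $c$ is even, then its two lifts have classes $\pm v$ for a primitive $v\in H_1(S_g)$. We write $[c]=\pm v$, and we have $\rho(T_c)=t_v^2$, where $t_v$ is the transvection. The reduction of $[c]$ mod 2 records the partition of $P$ given by $c$, and every nonzero class mod 2 occurs. The level 2 subgroup is transitive on primitive vectors with a given reduction, so every primitive vector is the class of an even curve.

An \emph{arc} is an embedded arc joining two distinct points of $P$ and otherwise missing $P$. When convenient we identify an arc $a$ with the even curve surrounding it. We write $\sigma_a$ for the half-twist, so that $\sigma_a^2=T_a$, and $G_a$ and $N_a$ for the stabilizers of $a$.

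\begin{lem}\label{lem:trans}
If $b_1$ and $b_2$ are arcs disjoint from an arc $a$, and $[b_1]=[b_2]$, then some element of $N_a$ takes $b_1$ to $b_2$.
\end{lem}

\begin{proof}
The two arcs have the same endpoints, so a pure $h\in G_a$ takes $b_1$ to $b_2$. Then $\rho(h)$ has level 2 and preserves $[a]=\pm u$ and $[b_1]=\pm v$. It suffices to realize every such matrix by an element of $G_a\cap G_{b_1}$.

Choose a disk disjoint from $a\cup b_1$ containing all but one of the remaining marked points. Let $W$ be the homology of its preimage, so that $\langle u,v\rangle^\perp=\langle u,v\rangle\oplus W$. A chain of arcs in the disk gives a basis $\{w_i\}$ of $W$. Using twists about odd curves we may assume that our matrix fixes $u$ and $v$. Using pure braids in the disk we may assume that it acts trivially on $\langle u,v\rangle^\perp/\langle u,v\rangle$. The elements $t_{u\pm w_i}^2t_{w_i}^{-2}$ and $t_{v\pm w_i}^2t_{w_i}^{-2}$ then reduce us to a matrix that is trivial on $\langle u,v\rangle^\perp$, and this is a product of powers of $t_u^2$, $t_v^2$, and $t_{u\pm v}^2$. In each case either sign will do. All of these squared transvections come from twists about $a$, $b_1$, the arcs of the chain, and band sums of two of them.
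\end{proof}

\p{The Birman exact sequence} Fix an arc $a$. Let $P'=P-\partial a$, a set of $m=2g\geq 6$ points, and let $G'$ and $N'\cong\SI(S_{g-1})$ be the analogues of $G$ and $N$ for $(\Sigma,P')$. Collapsing $a$ to a base point $*$ identifies $G_a/\langle\sigma_a\rangle$ with $M=\Mod(\Sigma,P',*)$, and we have
\[ 1\to F\to M\to G'\to 1,\qquad F=\pi_1(\Sigma-P',*). \]
We regard $M$ as a group of automorphisms of $F$, with $F$ acting by conjugation. Since $N_a\cap\langle\sigma_a\rangle=1$, we may also regard $N_a$ as a normal subgroup of $M$.

Let $E<F$ be the index 2 subgroup of loops that lift to $S_{g-1}$. Taking the class of a lift gives a surjection $\epsilon:E\to H=H_1(S_{g-1})$. The group $M$ acts on $H$ through a finite-index subgroup of $\Sp(H)$, and $F-E$ acts by $-I$. We use two facts from \cite[Theorems 1.2 and 4.2]{point}; see also \cite[Section 2]{factor}.
\begin{enumerate}
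\item The group $N_a$ maps onto $N'$, with kernel $K_a=N_a\cap F=\ker\epsilon$.
\item Let $\Delta$ be a disk containing $a$ and exactly one other marked point, and let $N_\Delta\cong\SI(S^1_{g-1})$ consist of the elements of $N$ supported outside $\Delta$. Then $N_\Delta$ maps onto $N'$, so $N_a=K_aN_\Delta$.
\end{enumerate}

\p{The Birman kernel} The group $K_a$ is free of infinite rank. Nevertheless, we have the following.

\begin{prop}\label{prop:kernel}
The group $K_a$ lies in a finitely generated subgroup of $N_a$.
\end{prop}

We use the following theorem \cite[Theorem B1]{BNS}, in the form given in \cite[Chapter A]{Strebel}. Let $\Gamma$ be a finitely generated group with a surjection onto $H$. Call a nonzero $\chi\in\Hom(H,\R)$ \emph{good} for $\Gamma$ if the elements with $\chi\leq0$ span a connected subgraph of the Cayley graph. If every nonzero $\chi$ is good, then the kernel of $\Gamma\to H$ is finitely generated.

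To test goodness, put $|f|=e^{\chi(f)}$. For $f\neq f'$ in $\Gamma$, let $d(f,f')$ be the infimum, over edge paths from $f$ to $f'$, of the maximum of $|\cdot|$ on the path. This defines an ultrametric. The group $\Gamma$ acts on the completion $Z$, and $f$ multiplies distances by $|f|$. So if $|f|\neq1$, then $f$ has a unique fixed point $\xi_f\in Z$.

\begin{lem}\label{lem:fix}
If $\Gamma$ fixes a point $\xi\in Z$, then $\chi$ is good.
\end{lem}

\begin{proof}
We have $d(f,\xi)=|f|\,d(1,\xi)$ for all $f$. Let $t$ be a generator or inverse generator with $|t|<1$, and suppose $|f|,|f'|\leq 1$. The rays $ft^j$ and $f't^j$ stay in $\{\chi\le 0\}$, and $d(ft^j,f't^j)<1$ for large $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
The map $\epsilon$ extends to $EN_a\to EN_a/N_a\cong H$. We claim that each nonzero $\chi_0\in\Hom(H,\R)$ has a neighborhood $U$ and a finite set $X\subset N_a$ such that every $\chi\in U$ is good for every finitely generated $\Gamma$ with $\langle E,X\rangle\leq\Gamma\leq EN_a$.

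Granting this, cover the unit sphere of $\Hom(H,\R)$ by finitely many such $U$, and let $\Gamma$ be generated by $E$ and the corresponding sets $X$. Then $\Gamma\cap N_a$ is finitely generated and contains $K_a$. We prove the claim in three steps.

\smallskip\noindent\emph{Step 1: generators.} A \emph{standard basis} is a tuple $(x_1,\dots,x_m)$ of simple loops, disjoint away from $*$, each surrounding one puncture, with $x_1\cdots x_m=1$. Standard bases are preserved by $M$, by cyclic permutation, and by Hurwitz moves, and they satisfy $\epsilon(x_1x_2)\neq0$. Fix one and let
\[ Y=\{x_ix_{i+1},\ x_ix_{i+2} : i\in\Z/m\}. \]
The group $\langle Y\rangle$ contains each $x_{i+1}^{-1}x_{i+2}$, hence each $x_i^{-1}x_j$, hence each $x_ix_j$. So $Y$ generates $E$.

Make $Y$ into a connected graph by joining $w=x_{i+3}x_{i+4}$ to each $u\in\{x_ix_{i+1},\,x_{i+1}x_{i+2},\,x_ix_{i+2}\}$. For each edge, Hurwitz moves give a standard basis $(z_1,\dots,z_m)$ with $u=z_1z_2$ and $w=z_3z_4$. Let $Y^+$ consist of $Y$ and the elements $z_5z_6$, one for each edge.

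The image of $M$ is Zariski dense in the irreducible variety $\Sp(H\otimes\R)$, which is transitive on nonzero vectors. After applying one element of $M$ to all our choices, we may therefore assume that $\chi_0$ vanishes on no element of $Y^+$. Let $U$ be a closed ball about $\chi_0$ on which this persists.

\smallskip\noindent\emph{Step 2: a family of twists.} Fix an edge and put
\[ x=z_3,\qquad y=x^{-1}ux,\qquad \gamma=x^{-1}wx,\qquad y'=x^{-1}z_5z_6x. \]
Conjugate the basis $(z_i)$ by $x^{-1}$, and then conjugate its third and fourth entries by $\gamma^k$, where $k\in\Z$. The result is a standard basis, so $\alpha=y\gamma^kx\gamma^{-k}$ is a simple loop around three punctures, with $y$ on one side and $y'$ on the other. The squared twist about this odd curve, or its inverse, is an element $\tau_k\in N_a$ with
\begin{equation}\label{eq:tau}
\tau_ky\tau_k^{-1}=\alpha^2y\alpha^{-2},\qquad \tau_ky'\tau_k^{-1}=y'.
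\end{equation}
Expanding $\alpha^2$ gives the identity
\begin{equation}\label{eq:alpha}
w^{-k}uw^k=\gamma^{-k}\,y^{-1}\,\alpha^2\,\gamma^k\,x^{-2}.
\end{equation}
Since $\epsilon(\gamma)=-\epsilon(w)$, we can choose the sign of $k$ so that $L=|\gamma|^k=|w|^{-k}$ exceeds 1 for all $\chi\in U$. Then $L\to\infty$ uniformly on $U$ as $|k|\to\infty$.

\smallskip\noindent\emph{Step 3: an estimate.} Suppose that $\chi\in U$ and that $\Gamma$ contains $E$ and $\tau_k$. Let $D$ be the diameter of $\{\xi_f:f\in Y\}$, let $o$ be a point of this set, and put $\|f\|=d(o,fo)$. The ultrametric inequality gives
\begin{equation}\label{eq:norm}
\|ff'\|\leq\max(\|f\|,|f|\,\|f'\|),\qquad \|f\|=\max(1,|f|)\,d(o,\xi_f)\ \text{ if } |f|\neq1.
\end{equation}
We write $\lesssim$ for an inequality up to a constant factor that does not depend on $k$, $\chi\in U$, or $\Gamma$.

The elements $x^{-2}$, $y^{\pm1}$, $y'$, and $\gamma$ are fixed words in $Y$. By \eqref{eq:norm} they have norm $\lesssim D$, and $\xi_y$, $\xi_{y'}$, $\xi_\gamma$ lie at distance $\lesssim D$ from $o$. Hence $\|\gamma^{-k}\|\lesssim D$ and $\|\gamma^k\|\lesssim LD$. The elements $\tau_k$ and $\alpha^2$ lie in $N_a$, so they are isometries. By \eqref{eq:tau},
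\[ d(\alpha^2\xi_y,\xi_{y'})=d(\tau_k\xi_y,\tau_k\xi_{y'})=d(\xi_y,\xi_{y'})\lesssim D, \]
and so $\|\alpha^2\|\lesssim D$. Now \eqref{eq:alpha} and \eqref{eq:norm} give
\[ \|w^{-k}uw^k\|\lesssim\max(D,\ L^{-1}D,\ L^{-1}D,\ L^{-1}\cdot LD,\ D)=D. \]
The fixed point of $w^{-k}uw^k$ is $w^{-k}\xi_u$. Therefore
\[ L\,d(\xi_u,\xi_w)=d(w^{-k}\xi_u,\xi_w)\lesssim D. \]

For each edge, fix $k$ so large that this forces $d(\xi_u,\xi_w)\leq D/2$, and let $X$ be the resulting set of elements $\tau_k$. Suppose $\Gamma$ contains $X$. The graph $Y$ is connected and $d$ is an ultrametric, so $D\leq D/2$, that is, $D=0$. Thus $E$ has a fixed point, necessarily unique. As $E$ is normal in $\Gamma$, this point is fixed by $\Gamma$, and Lemma~\ref{lem:fix} proves the claim.
\end{proof}

\p{The whole stabilizer} Call a subset of $N$ \emph{small} if it lies in a finitely generated subgroup of $N$. Smallness is preserved by taking finite unions, by passing to the generated subgroup, and by conjugating by a fixed element of $G$.

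\begin{prop}\label{prop:stab}
For every arc $a$, the group $N_a$ is small.
\end{prop}

\begin{proof}
Let $J$ be the set of $h\in G$ for which $\{[h,n]:n\in N_a\}$ is small. The identities
\[ [hh',n]=h[h',n]h^{-1}\,[h,n],\qquad [h^{-1},n]=h^{-1}[h,n]^{-1}h \]
show that $J$ is a subgroup. It contains $\sigma_a$, which centralizes $N_a$.

Let $b$ be an arc meeting $a$ in exactly one common endpoint, and let $\Delta$ be a regular neighborhood of $a\cup b$. Each $n\in N_a$ equals $kn'$ with $k\in K_a$ and $n'\in N_\Delta$. Since $n'$ commutes with $\sigma_b$, we have
\[ [\sigma_b,n]=[\sigma_b,k]\in(\sigma_bK_a\sigma_b^{-1})K_a. \]
So $\sigma_b\in J$ by Proposition~\ref{prop:kernel}. These half-twists together with $\sigma_a$ generate $G$, and hence $J=G$.

The group $G_a$ is finitely generated. Since $[hh',n]=[h,h'nh'^{-1}][h',n]$, the group $[G_a,N_a]$ is generated by the $[h,n]$ with $n\in N_a$ and $h$ in a finite symmetric generating set of $G_a$. So $[G_a,N_a]$ is small.

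Finally, $G_a/N_a$ is finitely presented: it maps onto $G'/N'$, a finite-index subgroup of $\PSp_{2g-2}(\Z)$, with virtually polycyclic kernel. Thus $N_a$ is the normal closure in $G_a$ of a finite set, and this set generates $N_a$ modulo $[G_a,N_a]$.
\end{proof}

\section{Homologous curves}\label{sec:conn}

In this section we fix a primitive $v\in H_1(S_g)$. Two even curves of class $\pm v$ are \emph{adjacent} if some arc is disjoint from both. They are \emph{equivalent} if they are joined by a chain of adjacencies.

\begin{thm}\label{thm:conn}
For $g\geq3$, all even curves of class $\pm v$ are equivalent.
\end{thm}

\p{States and moves} A \emph{state} consists of the following data, up to isotopy:
\begin{itemize}
\item finitely many disjoint circles in $\Sigma-P$, each with an even number of marked points on each side (parallel and inessential circles are allowed);
\item a black and white coloring of the complementary regions, with different colors on the two sides of each circle;
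\item a choice of one of the two lifts to $S_g$ of each circle.
\end{itemize}
We orient the circles as the boundary of the black regions, and require that the chosen lifts sum to $\pm v$ in homology.

A \emph{connector} is an embedded path in a region, missing $P$, that joins two different circles and has a lift joining their chosen lifts. There are two kinds of \emph{move}. We may \emph{delete} a circle that bounds a disk region with no marked points, or \emph{merge} two circles, and their lifts, by band sum along a connector. Each move yields a state with one circle fewer. We note two facts.
\begin{enumerate}
\item In a region with a marked point, any two boundary circles are joined by a connector, since a detour around the marked point changes sheets.
\item A region with no marked point is covered by two sheets. Two of its boundary circles are joined by a connector exactly when their chosen lifts lie on the same sheet.
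\end{enumerate}
Hence a region that supports no move is either a disk with marked points or an unmarked annulus whose chosen boundary lifts lie on different sheets. If a state has no moves at all, it consists of $k$ parallel copies of a curve $c$, all contributing the same homology class. Since $v$ is primitive, $k=1$. So every state can be reduced by moves to a single curve, which we call an \emph{outcome} of the state.

\begin{lem}\label{lem:cerf}
Any two even curves $c_0,c_1$ of class $\pm v$ underlie states that are related by a sequence of moves and inverse moves.
\end{lem}

\begin{proof}
Make $c_i$ into a state whose chosen lift $\tilde c_i$ has class $v$. There is a smooth map $f_i:S_g\to\R/2\Z$ with $f_i\circ s=-f_i$ that equals 0 over the black region and 1 over the white region, outside collars, and has regular level set $f_i^{-1}(1/2)=\tilde c_i$. The maps $f_0$ and $f_1$ are dual to the same class, so $f_1-f_0$ lifts to a real function $u$. The function $u+u\circ s$ is a constant $2j$ with $j\in\Z$. The maps $\phi_t=f_0+t(u-j)$ satisfy $\phi_t\circ s=-\phi_t$, and $\phi_1^{-1}(1/2)$ is a lift of $c_1$.

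The level set $\phi_t^{-1}(1/2)$ is disjoint from its image under $s$. So after an equivariant perturbation we may assume that it is regular except at finitely many times, when it undergoes one birth, death, or saddle. At a regular time it projects to a state, with the black regions given by $\phi_t\in(-1/2,1/2)$. Each transition is a move or an inverse move.
\end{proof}

\p{Two lemmas on arcs} Call a region \emph{large} if it contains at least four marked points.

\begin{lem}\label{lem:large}
If an arc $a$ lies in a large region of a state, then the state has an outcome disjoint from $a$.
\end{lem}

\begin{proof}
If the region has at least two boundary circles, it contains a connector missing $a$, since we can detour around a third marked point. Otherwise every move takes place in another region. After such a move, $a$ still lies in a large region, so we may induct on the number of circles.
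\end{proof}

\begin{lem}\label{lem:chain}
Let $A\subseteq A'$ be finite subsets of a sphere, with $|A|\geq3$. Consider embedded paths that join distinct points of $A$ and otherwise miss $A'$, up to isotopy. Any two are joined by a chain in which consecutive paths meet in exactly one common endpoint.
\end{lem}

\begin{proof}
One step can replace either endpoint by any other point of $A$, so we may assume the two paths have the same endpoints. They are then related by a sequence of pushes across single points of $A'$. The paths before and after one push bound a bigon. Join a vertex of the bigon to a third point of $A$ without crossing its sides.
\end{proof}

\p{Uniqueness of the outcome} The next lemma assigns to each state an equivalence class of curves that is unchanged by moves. Together with Lemma~\ref{lem:cerf}, it proves Theorem~\ref{thm:conn}.

\begin{lem}
All outcomes of a state $\mu$ are equivalent.
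\end{lem}

\begin{proof}
We induct on the number of circles. Each move from $\mu$ then determines one equivalence class of outcomes, and we must show that all moves \emph{agree}, that is, determine the same class. We have two tools.
\begin{itemize}
\item[(A)] Disjoint connectors that do not join the same pair of circles agree, since the two merges can be performed in either order with the same result.
\item[(B)] Connectors that miss a common arc in a large region agree, by Lemma~\ref{lem:large}.
\end{itemize}

Suppose a circle can be deleted. A merge involving that circle gives the same state as the deletion, and every other move commutes with the deletion. So all moves agree. If two different regions contain connectors, then all connectors agree by (A).

We may thus assume that there are no deletions and that all connectors lie in one region $X$. Let $c_1,\dots,c_r$ be its boundary circles. Each $c_i$ is the first of $k_i\geq1$ parallel circles, the last of which bounds a disk region $D_i$ with a positive even number of marked points. If some $D_i$ is large, we are done by (B). So assume each $D_i$ has exactly two marked points. In what follows we collapse $c_i$ to a point $z_i$, so that $X$ becomes a sphere.

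\smallskip\noindent\emph{Case 1: $X$ is large.} Every connector misses some arc in $X$, and those missing a given arc agree by (B). If two arcs in $X$ meet in exactly one common endpoint, then some connector misses both, since we can detour around a fourth marked point. By Lemma~\ref{lem:chain}, all connectors agree.

\smallskip\noindent\emph{Case 2: $X$ has two marked points.} Here $r=g\geq3$. Identify $X$ with the Riemann sphere, preserving orientation, so that the marked points are $0$ and $\infty$ and the moduli $|z_i|$ are distinct. The circles $|z|=|z_i|$ cut out $r-1\geq2$ annuli. Call a connector \emph{monotone} if it lies in one of these annuli. Each annulus contains one, since a turn around the annulus changes sheets. By (A), all monotone connectors agree.

Every connector is monotone for some identification: extend it to an embedded path from $0$ to $\infty$ through all the $z_i$, and send this path to the positive real axis. Any two identifications are joined by a path of identifications along which the moduli coincide finitely often, one pair at a time. When $|z_i|=|z_j|$, these two points divide their circle into two paths, exactly one of which is a connector. Up to isotopy it is monotone both just before and just after the coincidence. So all connectors agree.

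\smallskip\noindent\emph{Case 3: $X$ has no marked points.} Here $r=g+1\geq4$. The $z_i$ fall into two types, according to the sheet of the chosen lift, and the connectors are the paths joining points of the same type. Suppose that one type has at least three points. Its connectors agree by Lemma~\ref{lem:chain} and (A), and each connector of the other type is disjoint from one of them. So all connectors agree.

\smallskip
There remains the \emph{exceptional} case, in which $r=4$ and the types are $\{c_1,c_2\}$ and $\{c_3,c_4\}$. All other states with the same number of circles have now been treated, and we use a second induction, on $\min(k_1,k_2)$. A connector $\beta$ from $c_1$ to $c_2$ is disjoint from a unique connector $\beta^*$ from $c_3$ to $c_4$, and conversely. By (A) it suffices to show that the connectors $\beta$ agree.

Form $\mu'$ from $\mu$ as follows. Remove $c_1$ and $c_2$. Add circles $c_3'$ and $c_4'$ in $X$ parallel to $c_3$ and $c_4$, lifted to the sheet containing the chosen lift of $c_1$. Reverse the color of the part of $X$ bounded by $c_1,c_2,c_3',c_4'$. Merging $c_3'$ and $c_4'$ along $\beta^*$ gives the same state as merging $c_1$ and $c_2$ in $\mu$ along $\beta$. In particular $\mu'$ is a state, and it has as many circles as $\mu$.

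If $\min(k_1,k_2)=1$, then $\mu'$ has a connector in a region with marked points, so it is not exceptional. Otherwise $\mu'$ is exceptional with $k_1$ and $k_2$ each lowered by one. In either case all moves from $\mu'$ agree, and hence so do the connectors $\beta$.
\end{proof}

\section{Finite generation}\label{sec:fg}

In this section we prove Theorem~\ref{thm:main}. Call a subset $A\subseteq G$ \emph{tame} if $\bigcup_{h\in A}hXh^{-1}$ is small for every small $X\subseteq N$. Finite subsets of $G$ and small subsets of $N$ are tame. So are subsets, finite unions, and finite products of tame sets.

\begin{lem}\label{lem:cyclic}
For every even curve $c$, the group $\langle T_c\rangle$ is tame.
\end{lem}

\begin{proof}
For $t\in G$, let $B(t)$ be the subgroup of those $n\in N$ for which $\{t^knt^{-k}:k\in\Z\}$ is small. It suffices to show that $B(T_c)=N$. If $r\in B(t)$, then the elements $(rt)^kt^{-k}$ all lie in the small group generated by the $t^jrt^{-j}$. Consequently $B(t)\subseteq B(rt)$.

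Suppose $c'$ and $c''$ are adjacent curves of class $[c]$, both disjoint from an arc $a$. Both twists normalize $N_a$, so Proposition~\ref{prop:stab} gives $N_a\subseteq B(T_{c'})\cap B(T_{c''})$. Also $T_{c''}T_{c'}^{-1}\in N_a$. Hence $B(T_{c'})=B(T_{c''})$, and this group contains $T_{c''}T_{c'}^{-1}$. By Theorem~\ref{thm:conn}, we get $T_{c'}T_c^{-1}\in B(T_c)$ for every even curve $c'$ of class $[c]$.

Now let $n\in N$ and $t=T_c$. Then $r=[n,t]=T_{n(c)}T_c^{-1}$ lies in $B(t)$, and
\[ t^knt^{-k}=t^k(rt)^{-k}\,n. \]
These elements form a small set, so $n\in B(t)$.
\end{proof}

\begin{lem}\label{lem:tame}
For every arc $a$, the group $G_a$ is tame.
\end{lem}

\begin{proof}
We use the notation of Section~\ref{sec:stab}. The elements $y_i=x_ix_{i+1}$ with $1\leq i\leq 2g-2$ map to a basis of $H$, so
\[ F=\{1,x_1\}\,\langle y_1\rangle\cdots\langle y_{2g-2}\rangle\,K_a. \]
Each $y_i$ lifts to an element $T_cT_{c'}^{-1}$ of $G_a$, where $c$ and $c'$ are disjoint even curves. By Lemma~\ref{lem:cyclic} and Proposition~\ref{prop:kernel}, the kernel $\tilde F$ of $G_a\to G'$ is tame. So is $\tilde FN_a$, which is the kernel of $G_a\to G'/N'$.

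Tavgen \cite{Tavgen} proved that for $h\geq2$, every element of $\Sp_{2h}(\Z)$ is a product of boundedly many powers of elementary symplectic matrices. Each elementary matrix is a product of at most three commuting elements $t_w^{\pm1}$ with $w$ primitive. Since $g-1\geq2$, it follows that $\Sp(H)$ is a finite product of groups $\langle t_w\rangle$. Write each exponent as an even number plus 0 or 1, and move the remainders to the right by conjugation. This expresses $\Sp(H)$ as a finite union of sets
\[ \langle t_{w_1}^2\rangle\cdots\langle t_{w_r}^2\rangle\,\lambda,\qquad w_i\in H\text{ primitive},\quad\lambda\in\Sp(H). \]
Each $t_{w_i}^2$ is the image of a twist about an even curve $c_i$ in $(\Sigma,P')$, which we may take disjoint from $a$. Therefore $G_a$ is a finite union of sets $\tilde FN_a\langle T_{c_1}\rangle\cdots\langle T_{c_r}\rangle f$ with $f\in G_a$. These are tame by Lemma~\ref{lem:cyclic}.
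\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an arc $b$, and let $R$ be generated by the groups $N_a$ for all arcs $a$ disjoint from $b$. These arcs form one $G_b$-orbit, so $R$ is small by Proposition~\ref{prop:stab} and Lemma~\ref{lem:tame}.

Every even curve of class $[b]$ surrounds an arc with the same endpoints as $b$. If two distinct such arcs are adjacent, then an arc witnessing this lies outside both surrounding curves. So by Lemma~\ref{lem:trans}, every arc adjacent to $b$ lies in the orbit $R\cdot b$. This orbit is therefore closed under adjacency, and by Theorem~\ref{thm:conn} it contains $N\cdot b$. Thus $N=RN_b$. Both factors are small, so $N\cong\SI(S_g)$ is finitely generated.

The same holds for $\SI(S_g^1)\cong\SI(S_g)\times\Z$; see \cite[Theorem 4.2]{point}. In a finitely generated group every generating set has a finite generating subset, so the second statement follows from \cite{BMP}.
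\end{proof}

The equality $N=RN_b$ uses only Lemma~\ref{lem:trans} and Theorem~\ref{thm:conn}, and it shows that $\SI(S_g)$ is generated by reducible elements for $g\geq3$. Brendle and Margalit reduced Hain's conjecture to this statement \cite[Theorem 1.4]{point}, so we obtain a new proof of the main theorem of \cite{BMP}.

\section{Applications}

We now deduce the two remaining results of the introduction.

\subsection{The kernel of the Burau representation}

\begin{proof}[Proof of Corollary~\ref{cor:burau}]
For $n\leq3$ the group $\BI_n$ is cyclic, and $\BI_4$ is free of infinite rank \cite{Smythe}. For odd $n\geq5$, use $\BI_{2g+1}\cong\SI(S_g)\times\Z$ together with Theorem~\ref{thm:main} and the genus two result of \cite{MM}.

Let $n=2g\geq6$. The complement of a neighborhood of an arc $a$ in $\Sigma$ is a disk with $2g$ marked points, and its pure braid group is the pure subgroup of $G_a$. Since $\BI_{2g}=B_{2g}\cap\BI_{2g+1}$, this identifies $\BI_{2g}$ with $N_a$. The group $N_a$ maps onto $\SI(S_{g-1})$, and by Proposition~\ref{prop:kernel} the kernel lies in a finitely generated subgroup of $N_a$. So $\BI_{2g}$ is finitely generated exactly when $\SI(S_{g-1})$ is, that is, when $g\geq4$.
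\end{proof}

\subsection{Factoring arbitrary elements}

The length estimates below follow the method that Broaddus, Farb, and Putman \cite{BFP} used for the Torelli group.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $\sigma_1,\dots,\sigma_{2g}$ be the standard generators of $B_{2g+1}$. By \cite{BMP}, the group $\SI(S_g^1)$ is the normal closure of $(\sigma_1\sigma_2)^6$ and $(\sigma_1\sigma_2\sigma_3\sigma_4)^{10}$, which are twists about symmetric separating curves of genus 1 and 2. Let $\T_j$ be the set of their conjugates by words of length at most $j$.

By Theorem~\ref{thm:main}, we have $\T_{j+1}\subseteq\langle\T_j\rangle$ for some $j$. Conversely, this inclusion implies that $\langle\T_j\rangle$ is normal, hence equal to $\SI(S_g^1)$. The word problem in $B_{2g+1}$ is solvable, so a simultaneous search over all $j$ and all words finds such a $j$. Put $\T=\T_j$. The search also produces a table expressing each $\sigma_i^{\pm1}T\sigma_i^{\mp1}$, for $T\in\T$, as a word in $\T^{\pm1}$. Let $C_0$ bound the lengths of these words.

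The braid relators and the two twists above present a finite-index subgroup of $\Sp_{2g}(\Z)$. This is an irreducible nonuniform lattice of real rank $g\geq3$, so its Dehn function is quadratic \cite{LY}. In any presentation with quadratic Dehn function, there are van Kampen diagrams having quadratic area and linear diameter simultaneously \cite{GR}. So our input word is freely equal to a product of $O(\ell^2)$ conjugates of relators and their inverses, with conjugators of length $O(\ell)$. Find such a product by search, discard the conjugates of braid relators, and rewrite the other factors with the table, one conjugating letter at a time. The output has length $O(\ell^2)\,C_0^{O(\ell)}$.

For the lower bound, let $V=H_1(S_g^1;\R)$. The second Johnson homomorphism restricts to a homomorphism $\tau:\SI(S_g^1)\to\Hom(V,V^{\otimes3})$. If $c$ bounds a genus 1 subsurface with symplectic basis $p,q$, then
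\[ \tau(T_c)(p)=\pm(2\,p\otimes q\otimes p-q\otimes p\otimes p-p\otimes p\otimes q); \]
see \cite{Morita}. Fix a symmetric such $c$, extend its basis $p_1,q_1$ to an integral symplectic basis $\{p_i,q_i\}$, and declare this basis orthonormal. Let $A=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$. By A'Campo's theorem, some braid $h$ acts by $A$ on $\langle p_1,p_2\rangle$, by $A^{-1}$ on $\langle q_1,q_2\rangle$, and trivially on the other basis vectors.

The vectors $p=h^kp_1$ and $q=h^kq_1$ are orthogonal, so $\tau(h^kT_ch^{-k})$ has operator norm at least $\|p\|\,\|q\|\geq5^k$. Thus $h^kT_ch^{-k}$ has length $O(k)$ in $B_{2g+1}$, while its length in any finite generating set of $\SI(S_g^1)$ is at least a positive constant times $5^k$.
\end{proof}

\end{document}
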